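\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fu}{\mathfrak u}
\newcommand{\CB}{\mathcal B}
\newcommand{\CL}{\mathcal L}
\newcommand{\oH}{\operatorname{H}}
\newcommand{\Hct}{\operatorname{H}_{\mathrm{ct}}}
\newcommand{\oU}{\operatorname{U}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}
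\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{rems}[thm]{Remarks}
\newtheorem{exs}[thm]{Examples}

\begin{document}

\title[Low degree cohomologies of lattices]{Low degree cohomologies of lattices with unitary coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the vanishing theorem of Li and Sun to representations induced from arbitrary unitary representations of a parabolic subgroup. We deduce a Shapiro lemma for unitary induction from non-cocompact lattices, in a range of degrees that is additive over the simple factors and often exceeds the real rank. This enlarges the stable ranges of Li--Sun and of Bader--Sauer, and determines exactly which higher Kazhdan properties an irreducible lattice has.
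\end{abstract}

\maketitle

\section{Introduction}

\subsection{Induction from unitary representations of parabolic subgroups}
Let $G$ be a nontrivial connected semisimple Lie group with finite center and no compact factor, and let $G_1,\dots,G_l$ be its almost simple factors. Fix an irreducible finite-dimensional complex representation $F$ of $G$, and let $F_j$ be an irreducible constituent of $F|_{G_j}$. Lie algebras are denoted by Gothic letters, Hilbert spaces are separable, and induction is normalized.

We use three invariants from the paper of Li and Sun \cite{LS}. The first, $r_{G,F}$, is the least $i$ for which the continuous cohomology $\Hct^i(G;F\otimes\pi)$ is nonzero for some infinite-dimensional irreducible unitary representation $\pi$. The second is $r_G:=\min_F r_{G,F}$. The third, $q_{G,F}$, is the least $i$ for which some
\[
 \Hct^i(G;F\otimes \Ind_P^G(\chi\otimes\sigma))
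\]
is nonzero. Here $P=LN$ is a proper parabolic subgroup with unipotent radical $N$, $\sigma$ is an irreducible unitary representation of $L=P/N$, and $\chi$ is a positive character of $L$ which is \emph{dominant}, that is, nonnegative on the coroots of the roots of $\fn_\C$. The least element of the empty set is $\infty$. In these definitions one may pass to smooth vectors without changing the cohomology.

The theory of Vogan and Zuckerman \cite{VZ} gives $r_G=r_{G,\C}=\min_j r_{G_j}$; see \cite[Proposition 5.1]{LS}. The local theorem of Li and Sun \cite[Theorem 1.4]{LS} states that
\begin{equation}\label{lisun}
 q_{G,F}\geq r_G.
\end{equation}

\begin{dfn}
Put $s_j:=\min\{r_{G_j,F_j},\,q_{G_j,F_j}\}$, and
\[
 s_{G,F}:=s_1+\dots+s_l,\qquad R_G:=r_{G_1}+\dots+r_{G_l}.
\]
\end{dfn}

By \eqref{lisun} and \cite[Tables 1--3]{LS},
\[
 s_{G,F}\geq R_G\geq \max\{r_G,\ \rank_\R G\},\qquad s_{G,\C}=R_G.
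\]
Table \ref{tab} lists some simple groups for which $r_G$ exceeds the real rank.

\begin{table}[ht]
\caption{The real rank and $r_G$}\label{tab}
\centering
\begin{tabular}{c|c|c||c|c|c}
$G$ & rank & $r_G$ & $G$ & rank & $r_G$\\ \hline
$\mathrm{Sp}_{2n}(\C)$, $n\geq2$ & $n$ & $2n-1$ & split $G_2$ & $2$ & $3$\\
$\mathrm{SO}_{n}(\C)$, $n\geq7$ & $\lfloor n/2\rfloor$ & $n-2$ & split $F_4$ & $4$ & $8$\\
$\mathrm{Sp}(p,q)$, $p>q$ & $q$ & $2q$ & split $E_6$ & $6$ & $11$\\
$\mathrm{SL}_n(\mathbb H)$, $n\geq4$ & $n-1$ & $2n-2$ & split $E_7$ & $7$ & $15$\\
$E_8(\C)$ & $8$ & $57$ & split $E_8$ & $8$ & $29$
\end{tabular}
\end{table}

Our local result allows the unipotent radical to act on the inducing representation.

\begin{thm}\label{local}
Let $P$ be a parabolic subgroup of $G$, let $\chi$ be a dominant positive character of $P$, and let $\pi$ be any unitary representation of $P$. Then
\[
 \Hct^i(G;F\otimes\Ind_P^G(\chi\otimes\pi))=\{0\}\qquad\text{for all } i<\sum_{j:\,G_j\not\subset P}s_j .
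\]
If $P$ is proper, this includes all $i<r_G$.
\end{thm}

\begin{rem}
The proof of \eqref{lisun} rests on Kostant's computation of $\oH^*(\fn_\C;F)$, and so needs $N$ to act trivially. We reduce Theorem \ref{local} to two cases: either $N$ acts trivially, or $\chi=1$. In any other case, we show that a counterexample gives another one whose character is closer to $1$. The new character comes from an optimal destabilizing direction, in the sense of Kempf \cite{Ke}, for the spectrum of $\pi$ on a subgroup of $N$. The inequality \eqref{lisun} is used, not reproved.
\end{rem}

\subsection{Low degree cohomologies of lattices}
Let $\Gamma$ be a lattice in $G$ which is irreducible, meaning that $\Gamma G_j$ is dense in $G$ for every $j$. It need not be arithmetic or cocompact. Let $V$ be a unitary representation of $\Gamma$, and let $\Ind_\Gamma^GV$ be the unitarily induced representation, which consists of \emph{square integrable} functions. Restriction to $\Gamma$, followed by evaluation of smooth vectors at $1$, gives a map
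\begin{equation}\label{shmap}
 \Hct^i(G;F\otimes\Ind_\Gamma^GV)\rightarrow \oH^i(\Gamma;F\otimes V).
\end{equation}
All cohomology groups in this paper are unreduced. For cocompact $\Gamma$ the map \eqref{shmap} is bijective in every degree, by Shapiro's lemma.

\begin{thm}\label{shapiro}
For all $\Gamma$, $F$ and $V$, the map \eqref{shmap} is bijective if $i<s_{G,F}$, and injective if $i=s_{G,F}$.
\end{thm}

Our main theorem concerns the map
\begin{equation}\label{invmap}
 (F\otimes V)^\Gamma\otimes\Hct^i(G;\C)\rightarrow \oH^i(\Gamma;F\otimes V)
\end{equation}
given by restriction and cup product.

\begin{thm}\label{main}
For all $\Gamma$, $F$ and $V$, the map \eqref{invmap} is injective if $i\leq s_{G,F}$, and bijective if $i<r_G$. It is bijective for all $i<s_{G,F}$, and hence for all $i<R_G$, in each of the following cases:
\begin{enumerate}
\item[(a)] $\fg$ is simple;
\item[(b)] $V$ is finite-dimensional;
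\item[(c)] for every $j$ such that $F_j$ is trivial, the group $G_j$ has property {\rm (T)}, and $\Gamma$ acts trivially on every subrepresentation of $V$ that extends to a unitary representation of $G/G_j$.
\end{enumerate}
\end{thm}

Following Bader and Sauer \cite{BS}, say that $\Gamma$ has property $(T_n)$ if $\oH^i(\Gamma;V)=\{0\}$ for all $i\leq n$ and all unitary $V$ with $V^\Gamma=\{0\}$. The next corollary shows that, for $F=\C$ and for every lattice, neither the general bound $r_G$ nor the bound $R_G$ in cases (a) and (c) can be increased.

\begin{cor}\label{sharp}
The lattice $\Gamma$ has property $(T_n)$ if and only if $n<r_G$. Moreover, $\oH^{R_G}(\Gamma;V)\neq\{0\}$ for some unitary $V$ of which no nonzero subrepresentation extends to any $G/G_j$.
\end{cor}

Finally we turn to the setting of \cite{LS}. Let $\mathsf G$ be a connected reductive group over $\Q$. Let $G^+$ be the identity component of the subgroup of $\mathsf G(\R)$ on which all $\Q$-characters have absolute value $1$. For each $\Q$-almost simple normal subgroup $\mathsf H$ with $\mathsf H(\R)$ noncompact, add up the numbers $r_{H'}$ over the noncompact almost simple factors $H'$ of $\mathsf H(\R)$. Let $R(\mathsf G)$ be the least of these sums.

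\begin{cor}\label{arith}
For every arithmetic subgroup $\Gamma\subset \mathsf G(\Q)\cap G^+$ and every irreducible finite-dimensional representation $F$ of $G^+$, the map
\[
 F^\Gamma\otimes\Hct^i(G^+;\C)\rightarrow\oH^i(\Gamma;F)
\]
is bijective if $i<R(\mathsf G)$, and injective if $i=R(\mathsf G)$.
\end{cor}

\begin{rems}
(a) The first general stable range is due to Borel \cite{Bo2}. Using the work of Franke \cite{Fr}, Li and Sun \cite[Theorem 1.8]{LS} obtained the range $i<r_G$ for congruence groups and $V=\C$. Theorem \ref{main} removes both restrictions, and Corollary \ref{arith} replaces their minimum over the archimedean places by the sum. We do not recover the injectivity up to degree $q_{G,F}$ in \cite[Theorem 1.7]{LS} when $q_{G,F}>s_{G,F}$.

(b) Grobner \cite{Gr} showed that in low degrees the cohomology of a congruence group comes from square integrable automorphic forms. His bound grows with the number of archimedean places, so many congruence cases of Corollary \ref{arith} can also be reached through his theorem. Our proof uses no automorphic forms. We do not claim that the bound in Corollary \ref{arith} is attained by every $\mathsf G$.

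(c) Bader and Sauer \cite[Theorems B, C and D]{BS} treated all irreducible lattices and unitary coefficients, for $F=\C$ and $i<\rank_\R G$. In particular they proved that $G$ and its cocompact lattices have $(T_{r_G-1})$, and that every irreducible lattice has $(T_n)$ for $n<\min\{r_G,\rank_\R G\}$. Condition (c) of Theorem \ref{main} is modelled on their Theorem D. Their substitute for Theorem \ref{shapiro} uses the polynomial filling inequalities of Leuzinger and Young \cite{LY}, which stop at the rank. For real rank one, L\'opez Neumann and Paucar \cite{LP} went beyond the rank; for instance they proved $(T_3)$ for all lattices in $F_4^{-20}$. See \cite{BBBS} for $L^p$-coefficients below the rank, \cite{BGGS} for the unitary cohomology of $G$ itself, and \cite{BHKM} for the failure of $(T_{n-1})$ for $\mathrm{SL}_n(\Z)$, $n=3,4$.

(d) Weighted $L^2$-spaces on $\Gamma\backslash G$ are the basic tool of \cite{Fr}. We move the weight from moderate growth to square integrability in small steps. Each step uses Witten's deformation of the differential \cite{Wi} and a decay estimate of Agmon's type \cite{Ag}. The local theorem supplies the spectral gap at infinity that this estimate requires.
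\end{rems}

\begin{exs}
(a) The Chevalley group $E_8(\Z)$ has property $(T_{28})$ and not $(T_{29})$, whereas \cite{BS} gives $(T_7)$. For $E_8(\Z[\sqrt{-1}])$, property $(T_7)$ improves to $(T_{56})$.

(b) Let $\Gamma$ have finite index in $\mathrm{Sp}_{2n}(\mathcal O)$, where $n\geq3$ and $\mathcal O$ is the ring of integers of a number field with $a\geq1$ real places and $b$ complex places. Take $V=\C$. The map \eqref{invmap} is bijective for $i<n$ by \cite{LS}, and for $i<(a+b)n$ and $F=\C$ by \cite{BS}. Theorem \ref{main} gives $i<an+b(2n-1)$ for every $F$.
\end{exs}

\section{Preliminaries on cochains and their Laplacians}

After replacing $G$ by a finite cover, and its subgroups by their preimages, we may assume that $G=G_1\times\dots\times G_l$. Fix a Cartan decomposition $\fg=\fk\oplus\fs$, with involution $\theta$ and maximal compact subgroup $K$. The Killing form $\la\,,\ra$ gives a metric on $X:=G/K$. Give $F$ an inner product for which $K$ is unitary and $\fs$ is self-adjoint, and put $E^i:=\wedge^i\fs^*\otimes F$.

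\subsection{Twisted differentials}
For a unitary representation $\Pi$ of $G$, an \emph{$i$-cochain} is an element of the Hilbert space $(E^i\otimes\Pi)^K$. It is \emph{smooth} if its coefficients are smooth vectors. The smooth cochains, with the relative Lie algebra differential $d$, compute $\Hct^*(G;F\otimes\Pi)$; see \cite[Chapter IX]{BW}.

Suppose that $\Pi=\Ind_H^G\pi$, where $\pi$ is a unitary representation of a closed subgroup $H$, possibly $G$ itself. We realize $\Pi$ on left $H$-equivariant functions on $G$. Cochains can then be multiplied by bounded $H$-invariant functions on $X$. By a \emph{potential} we mean a smooth function $f:X\to\R$ such that $df$ is $H$-invariant, and each right derivative of positive order of the lift of $f$ to $G$ is bounded. Put
\[
 d_f:=e^{-f}\,d\,e^{f}=d+df\wedge,\qquad D_f:=d_f+d_f^*.
\]
Then $D_f^2$ preserves degrees, and at every point
\begin{equation}\label{change}
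 |(D_f-D_{f'})\omega|=|df-df'|\,|\omega|.
\end{equation}

\begin{lem}\label{basic}
{\rm (a)} The operator $D_f$ is essentially self-adjoint on the smooth cochains. The domain of the $m$-th power of its closure is the space of cochains with $m$ derivatives in $\Pi$, with an equivalent norm.

{\rm (b)} The closure of $d_f$ equals its maximal extension in the sense of distributions. The complex $(\dom d_f,d_f)$ has the same cohomology as its subcomplex of smooth cochains.

{\rm (c)} Every bounded $H$-invariant Lipschitz function $\varphi:X\to\R$ preserves $\dom D_f$, and $|D_f(\varphi\omega)-\varphi D_f\omega|=|d\varphi|\,|\omega|$ almost everywhere.
\end{lem}
\begin{proof}
By Kuga's lemma \cite[Chapter II, \S2]{BW}, $D_0^2$ is the difference of the Casimir operators of $F$ and $\Pi$. On cochains it differs from Nelson's Laplacian of $\Pi$ by a bounded operator commuting with it. So (a) holds for $f=0$ by \cite{Ne}. The operator $D_f-D_0$ is symmetric and bounded on every Sobolev space, and (a) follows in general.

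Essential self-adjointness implies that the minimal and maximal extensions of $d_f$ agree \cite[\S3]{BL}. To define the maximal extension it suffices to test against $H$-averages of compactly supported smooth functions, since these are dense in the smooth vectors \cite{Po}. The chain map $e^{-D_f^2}$ takes values in the smooth cochains. It is homotopic to the identity through $d_f^*\int_0^1e^{-uD_f^2}\,du$, which is bounded and preserves smoothness. This proves (b). Part (c) is the Leibniz rule.
\end{proof}

From now on these operators are closed. Elements of $\ker D_f$ are called \emph{harmonic}. They are smooth, and
\begin{equation}\label{hodge}
 \ker d_f=\ker D_f\oplus\overline{\operatorname{im}d_f}.
\end{equation}
We say that $D_f$ has \emph{gap $c>0$ in degree $i$} if $\|D_f\omega\|\geq c\|\omega\|$ for all $i$-cochains $\omega\in\dom D_f$. Then $D_f^2$ is invertible in degree $i$, and every closed $i$-cochain $\omega$ equals $d_fd_f^*D_f^{-2}\omega$, so the $i$-th cohomology vanishes. If the inequality is only required of the cochains that vanish outside a given $H$-invariant subset of $X$, we speak of a gap \emph{on} that subset.

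\subsection{An estimate of Agmon's type}

\begin{lem}\label{agmon}
Let $h$ be a smooth $H$-invariant real function on $X$ with $|dh|\leq b$. Assume that $D_f$ has gap $c$ in degree $i$ on $\{h\geq T\}$, and let $0<\eps<c/b$. If $\omega\in\dom D_f$ has degree $i$ and $\|e^{\eps h}D_f\omega\|<\infty$, then $\|e^{\eps h}\omega\|<\infty$.
\end{lem}
\begin{proof}
Put $\varphi_n:=\min\{e^{\eps\max(h-T,0)}-1,\,n\}$. It vanishes on $\{h\le T\}$, and $|d\varphi_n|\leq\eps b(\varphi_n+1)$. By Lemma \ref{basic}(c),
\[
 c\|\varphi_n\omega\|\leq\|\varphi_nD_f\omega\|+\eps b\,(\|\varphi_n\omega\|+\|\omega\|).
\]
Hence $\|\varphi_n\omega\|$ is bounded in $n$, and monotone convergence finishes the proof.
\end{proof}

\subsection{Parabolic induction and limits of cochains}\label{secpar}
Let $P$ be a parabolic subgroup of $G$, possibly $G$. Write $P=LN$ with $L=P\cap\theta(P)$, and let $\fa_P$ be the intersection of $\fs$ with the center of $\fl$. The positive characters of $P$ are the characters $e^\nu$ with differential $\la\nu,\cdot\,\ra$, for $\nu\in\fa_P$. Dominance means that the eigenvalues of $\ad\nu$ on $\fn$ are nonnegative. Define
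\[
 f_{P,\nu}(pK):=\log e^\nu(p)\qquad(p\in P).
\]
This is a potential for $H=P$. It is linear in $\nu$, and its differential at the base point is $\la\nu,\cdot\,\ra$. Thus $|df_{P,\nu}|=|\nu|$ everywhere.

For $\nu\in\fs$, let $P_\nu$ be the parabolic subgroup whose Lie algebra is the sum of the nonnegative eigenspaces of $\ad\nu$, and put $f_\nu:=f_{P_\nu,\nu}$. If $\nu\in\fa_P$ is dominant, then $P\subset P_\nu$ and $f_{P,\nu}=f_\nu$. In that case we write $d_\nu$ and $D_\nu$ for the operators on the cochains of $\Ind_P^G\pi$ defined by $f_\nu$. Multiplication by $e^{f_\nu}$ shows that $d_\nu$ computes $\Hct^*(G;F\otimes\Ind_P^G(e^\nu\otimes\pi))$.

Since $G=PK$, evaluation at $1$ identifies the $i$-cochains of $\Ind_P^G\pi$ isometrically with $(E^i\otimes\pi)^{K\cap P}$. Smooth cochains correspond to tensors whose coefficients are smooth for $\pi$. Since $\fg=\fp+\fk$, the operator $D_\nu$ then becomes the action of an element of $\operatorname{End}(E^\bullet)\otimes\oU(\fp_\C)$ that does not depend on $\pi$. The following lemma is stated in this picture. Ultrapowers are used for a similar purpose in \cite{BS}.

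\begin{lem}\label{limit}
Let $\nu\in\fa_P$ be dominant, and let $\omega_n\in\dom D_\nu$ be $i$-cochains of $\Ind_P^G\pi$ with $\|\omega_n\|=1$ and $\|D_\nu\omega_n\|\to0$. Let $J\subset\oU(\fp_\C)$ be an $\Ad(P)$-stable subspace, possibly zero. Assume that for every $u\in J$ there is a sequence $\eps_n\to0$ with
\begin{equation}\label{weak}
 |(\omega_n,\pi(u^*)\eta)|\leq\eps_n\|\eta\|\qquad\text{for all }\eta\in E^i\otimes\pi^\infty,
\end{equation}
where $u^*$ is the formal adjoint of $u$. Then there is a unitary representation $\pi'$ of $P$, weakly contained in $\pi$ and annihilated by $J$, such that $\Ind_P^G\pi'$ has a nonzero $D_\nu$-harmonic $i$-cochain.
\end{lem}
\begin{proof}
Put $\eta_n:=e^{-D_\nu^2}\omega_n$. Then $\|\eta_n-\omega_n\|\to0$ and $\|D_\nu\eta_n\|\to0$. By Lemma \ref{basic}(a), the sequence $\pi(u)\eta_n$ is bounded for each $u\in\oU(\fp_\C)$. For $u\in J$,
\[
 \|\pi(u)\eta_n\|^2=(\omega_n,\pi(u^*)\pi(u)\eta_n)+(\eta_n-\omega_n,\pi(u^*u)\eta_n)\to0 .
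\]
The sequence $(\eta_n)$ defines a $(K\cap P)$-invariant unit tensor $\eta$ with coefficients in a Hilbert ultrapower of $\pi$. Let $\pi'$ be the closed span of the $P$-translates of these coefficients. The estimate
\[
 \|\pi(\exp tY)v-v-t\pi(Y)v\|\leq t^2\|\pi(Y)^2v\|\qquad(Y\in\fp)
\]
shows that $\pi'$ is continuous, that $\eta$ is smooth, and that $\pi'(u)\eta$ is represented by $(\pi(u)\eta_n)$. Thus $D_\nu\eta=0$. The space $J$ annihilates the coefficients of $\eta$, hence their translates, and hence all smooth vectors of $\pi'$. Finally, the matrix coefficients of these translates are ultralimits of equicontinuous sequences of matrix coefficients of $\pi$. This gives the weak containment.
\end{proof}

\subsection{Simple groups and products}

\begin{lem}\label{simple}
Assume that $\fg$ is simple. Let $\Pi$ be a unitary representation of $G$, and let $i<r_{G,F}$.

{\rm (a)} If $F$ is nontrivial or $\Pi^G=\{0\}$, then every $D_0$-harmonic $i$-cochain is zero.

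{\rm (b)} If $F$ is nontrivial, or if $G$ has property {\rm (T)} and $\Pi^G=\{0\}$, then $D_0$ has a gap in degree $i$.
\end{lem}
\begin{proof}
Write $\Pi$ as a direct integral of irreducible representations. The operator $D_0$ decomposes accordingly. A nontrivial fiber is infinite-dimensional, so it has no nonzero harmonic $i$-cochain, by \eqref{hodge} and the definition of $r_{G,F}$. If $\Pi^G=\{0\}$, the trivial fibers form a null set. If $F$ is nontrivial, then $D_0^2$ is a positive scalar on a trivial fiber, by Kuga's lemma. This proves (a). Part (b) follows from (a) and Lemma \ref{limit} with $P=G$, because under (T) a representation weakly contained in $\Pi$ has no invariant vector when $\Pi$ has none.
\end{proof}

For general $G$, a parabolic subgroup is a product $P=\prod P_j$, and $f_\nu$ is a sum of functions $f_{\nu_j}$ on the factors of $X$. Hence $D_\nu=\sum_jD^{(j)}$, where the $D^{(j)}$ are symmetric and anticommute. Up to signs, $D^{(j)}$ is the operator $D_{\nu_j}$ for the pair $(G_j,F_j)$ and a multiple of $(\Ind_P^G\pi)|_{G_j}$. This representation of $G_j$ is unitarily induced from $P_j$. Each $(D^{(j)})^2$ preserves the multidegree $\mathbf i=(i_1,\dots,i_l)$. Therefore, for smooth $\omega$,
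\begin{equation}\label{product}
 \|D_\nu\omega\|^2=\sum_{\mathbf i}\sum_j\|D^{(j)}\omega_{\mathbf i}\|^2 .
\end{equation}

\section{Preliminaries on reduction theory}

In this section $\Gamma$ is not cocompact. Let $\CB$ be the set of $1$-forms $df_\nu$ on $X$, where $\nu\in\fs$ is a unit vector with a nonzero component in every $\fg_j$. The functions $-f_\nu$ are Busemann functions. The set $\CB$ is stable under the isometries of $X$, so it does not depend on the base point. The stabilizer of $df_\nu$ in $G$ is $P_\nu$.

\subsection{A map to the Weyl chamber}

\begin{lem}\label{chamber}
There are a Euclidean space $\fa$, a basis $\Sigma$ of $\fa^*$, a constant $T_0$, and a $\Gamma$-invariant Lipschitz map $\Lambda:X\to\fa$ with the following properties, where $\fa^+:=\{Y:\alpha(Y)\geq0\text{ for all }\alpha\in\Sigma\}$.

{\rm (a)} The map $\Lambda$ is proper on $\Gamma\backslash X$, and its image lies within a bounded distance of $\fa^+$.

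{\rm (b)} Let $\nu\in\fa^+$ be a unit vector. Near each point of
\[
 X_\nu:=\{x:\alpha(\Lambda(x))>T_0\text{ for all }\alpha\in\Sigma\text{ with }\alpha(\nu)>0\},
\]
the differential of $\la\nu,\Lambda\ra$ agrees with an element of $\CB$.
\end{lem}
\begin{proof}
Suppose that $G$ has real rank one. By \cite{GR} there is a $\Gamma$-invariant family of disjoint open horoballs with cocompact complement. Take $\fa=\R$, $\fa^+=[0,\infty)$ and $T_0=0$, and let $\Lambda$ be the distance to this complement.

Otherwise, by Margulis' theorem \cite[Chapter IX]{Mar}, $\fg$ has a $\Q$-structure whose adjoint group $\mathsf G$ is $\Q$-simple and isotropic, such that $\Ad\Gamma$ is an arithmetic subgroup of $\mathsf G(\Q)$. Let $\fg_\Z\subset\fg_\Q$ be a $\Gamma$-stable lattice. Let $\fa$ be the real Lie algebra of a maximal $\Q$-split torus, and choose the base point $o$ so that $\fa\subset\fs$. Let $\Sigma$ be a set of simple $\Q$-roots. Finitely many rational translates of a Siegel set cover $\Gamma\backslash X$ \cite[\S\S12--13]{Bo1}. Hence there is a finite set $S\subset\mathsf G(\Q)$ such that every $x\in X$ is within a fixed distance of a point
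\begin{equation}\label{siegel}
 g\exp(Y)\,o,\qquad g\in(\Ad\Gamma) S,\quad Y\in\fa^+ .
\end{equation}

For $\alpha\in\Sigma$, let $\mathsf P_\alpha$ be the standard maximal $\Q$-parabolic subgroup whose nilradical $\fn_\alpha$ contains the root space of $\alpha$. Let $\varpi_\alpha\in\fa$ be dual to the sum of the roots in $\fn_\alpha$, counted with multiplicity. Then $\alpha(\varpi_\alpha)>0$, and the other simple roots vanish on $\varpi_\alpha$. For each $\mathsf G(\Q)$-conjugate $\mathsf P$ of $\mathsf P_\alpha$, with nilradical $\fn_{\mathsf P}$, let $v_{\mathsf P}$ generate the top exterior power of $\fn_{\mathsf P}\cap\fg_\Z$. Each $x\in X$ defines a norm $|\cdot|_x$ on $\wedge\fg$, with $|gv|_{gx}=|v|_x$. Define $\Lambda$ by
\begin{equation}\label{maxdef}
 \la\varpi_\alpha,\Lambda(x)\ra:=\max_{\mathsf P}\,(-\log|v_{\mathsf P}|_x)\qquad(\alpha\in\Sigma).
\end{equation}
The $v_{\mathsf P}$ are distinct nonzero points of a lattice, so locally this is a maximum of finitely many functions. It is $\Gamma$-invariant and Lipschitz.

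Let $x$, $g$ and $Y$ be as in \eqref{siegel}. Uniformly in $\mathsf P$ and $x$,
\[
 -\log|v_{\mathsf P}|_x=-\log|\exp(-Y)g^{-1}v_{\mathsf P}|_o+O(1).
\]
All the vectors $g^{-1}v_{\mathsf P}$ lie in one lattice of the $\Q$-representation generated by $v_{\mathsf P_\alpha}$. So their nonzero $\fa$-weight components have norms bounded below. In this representation, $v_{\mathsf P_\alpha}$ spans the weight space of $\varpi_\alpha$. Every other weight is obtained from $\varpi_\alpha-\alpha$ by subtracting a nonnegative combination of simple roots. Consequently
\[
 -\log|v_{\mathsf P}|_x\leq\la\varpi_\alpha,Y\ra-\alpha(Y)+O(1)\qquad\text{if }\mathsf P\neq g\mathsf P_\alpha g^{-1}.
\]
For $\mathsf P=g\mathsf P_\alpha g^{-1}$, the vector $g^{-1}v_{\mathsf P}$ is one of finitely many multiples of $v_{\mathsf P_\alpha}$, and $-\log|v_{\mathsf P}|_x=\la\varpi_\alpha,Y\ra+O(1)$. Thus $\Lambda(x)=Y+O(1)$, which proves (a).

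The same estimates give a constant $T_0$ such that, if $\alpha(\Lambda(x))>T_0$, the maximum in \eqref{maxdef} is attained only at $g\mathsf P_\alpha g^{-1}$. Write $\nu=\sum n_\alpha\varpi_\alpha$, so that $n_\alpha>0$ exactly when $\alpha(\nu)>0$. If $x\in X_\nu$, then for $y$ near $x$,
\[
 \la\nu,\Lambda(y)\ra=\sum n_\alpha f_{\varpi_\alpha}(g^{-1}y)+\text{constant}=f_\nu(g^{-1}y)+\text{constant}.
\]
The Lie algebra of $P_\nu$ is proper and defined over $\Q$. As $\mathsf G$ is $\Q$-simple, it contains no $\fg_j$. Hence $df_\nu\in\CB$, and (b) follows.
\end{proof}

The element of $\CB$ in (b) is unique, by real analyticity. It therefore defines a locally constant $\Gamma$-equivariant map $\zeta_\nu:X_\nu\to\CB$.

\subsection{A height function}
Exhaustion functions of $\Gamma\backslash X$ without critical points at infinity go back to Raghunathan \cite{Ra}. We need one whose differential is close to $\CB$.

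\begin{prp}\label{height}
There is a $\Gamma$-invariant potential $h\geq0$, proper on $\Gamma\backslash X$, with the following property. For every $\delta>0$ there are $T>0$ and finitely many triples $(U_a,\chi_a,\zeta_a)$ such that
\begin{itemize}
\item $U_a\subset X$ is open and $\Gamma$-invariant, and $\chi_a$ is a bounded $\Gamma$-invariant real Lipschitz function with support in $U_a$;
\item $\zeta_a:U_a\to\CB$ is locally constant and $\Gamma$-equivariant, and for $x\in U_a$ the form $dh-\zeta_a(x)$ has norm at most $\delta$ at $x$;
\item on $\{h\geq T\}$, one has $\sum\chi_a^2=1$, and $\sum|d\chi_a|^2\leq\delta^2$ almost everywhere.
\end{itemize}
\end{prp}
\begin{proof}
Take a smooth bi-$K$-invariant function $\kappa\geq0$ on $G$ of integral $1$, supported on the elements that move the base point by at most $1$. For a function $\psi$ on $X$ put $\psi^\kappa(gK):=\int_G\psi(gyK)\kappa(y)\,dy$. Derivatives of $\kappa$ have integral zero. So each derivative of positive order of $\psi^\kappa$ at $x$ is bounded by a constant times the oscillation of $\psi$ on the ball $B(x,2)$. Also, $f_\nu^\kappa-f_\nu$ is constant. Put $h:=|\Lambda|^\kappa$. This is a $\Gamma$-invariant potential, and $h-|\Lambda|$ is bounded.

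Let $\delta'>0$. Each unit vector $\nu\in\fa^+$ has an open neighborhood $O_\nu$ in the unit sphere of $\fa$, of diameter at most $\delta'$, on whose closure all $\alpha\in\Sigma$ with $\alpha(\nu)>0$ are positive. Choose finitely many $\nu_a$, and smooth functions $\psi_a$ with compact support in $O_{\nu_a}$, such that $\sum\psi_a^2=1$ near the unit vectors of $\fa^+$. For large $T'$ put
\[
 U_a:=\{x:|\Lambda(x)|>T',\ \Lambda(x)/|\Lambda(x)|\in O_{\nu_a}\}.
\]
For $x\in U_a$, the ball $B(x,2)$ lies in $X_{\nu_a}$, and $|\Lambda|-\la\nu_a,\Lambda\ra$ has oscillation $O(\delta')$ on it. The implied constant depends only on the Lipschitz constant of $\Lambda$. Thus $\zeta_a:=\zeta_{\nu_a}|_{U_a}$ has the required property if $\delta'$ is small enough.

Let $\chi_a$ be the product of $\psi_a(\Lambda/|\Lambda|)$ with a smooth function of $|\Lambda|$ that is $0$ below $T'+1$ and $1$ above $T'+2$. As $|\Lambda|\to\infty$, we have $|d\chi_a|=O(1/|\Lambda|)$, and $\Lambda/|\Lambda|$ approaches $\fa^+$. Any large $T$ therefore works.
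\end{proof}

\subsection{Forms of moderate growth}
Give $F$ the norm $v\mapsto|g^{-1}v|$ at the point $gK$. The cochains of $\Ind_\Gamma^GV$ are then the $\Gamma$-equivariant $(F\otimes V)$-valued forms on $X$ that are square integrable modulo $\Gamma$, and $d$ is the exterior derivative \cite[Chapter VII]{BW}.

Let $\CL_{\mathrm{loc}}$ be the complex of equivariant forms $\omega$ such that $\omega$ and $d\omega$ are locally square integrable. By the Poincar\'e lemma, both $\CL_{\mathrm{loc}}$ and its subcomplex of $C^\infty$ forms compute $\oH^*(\Gamma;F\otimes V)$. For $t\geq0$ put
\[
 \CL_t:=\{\omega\in\CL_{\mathrm{loc}}:\|e^{-th}\omega\|+\|e^{-th}d\omega\|<\infty\}.
\]
Multiplication by $e^{-th}$ identifies $\CL_t$ with $(\dom d_{th},d_{th})$. By Lemma \ref{basic}(b), the map \eqref{shmap} is the one induced by $\CL_0\subset\CL_{\mathrm{loc}}$. The next lemma is a version, for Hilbert space coefficients, of Borel's results on forms with growth conditions \cite{Bo2}.

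\begin{lem}\label{moderate}
The map $\varinjlim_t\oH^i(\CL_t)\to\oH^i(\Gamma;F\otimes V)$ is bijective for all $i$.
\end{lem}
\begin{proof}
By Proposition \ref{height}, there is $T>0$ with $|dh|\geq1/2$ on $\{h\geq T\}$. Let $\phi_u$ be the flow of $-\operatorname{grad}h$, and put $\varrho_u(x):=\phi_{4uh(x)}(x)$ for $0\leq u\leq1$. This is a smooth equivariant homotopy from the identity to a map $\varrho_1$ into the cocompact set $\{h\leq T\}$. The gradient and Hessian of $h$ are bounded. Using Gronwall's inequality for the last estimate, we get
\[
 h(\varrho_u(x))\leq h(x),\qquad \operatorname{dist}(x,\varrho_u(x))\leq Ch(x),\qquad |d\varrho(u,x)|\leq Ce^{Ch(x)} .
\]
Here $C$ denotes varying constants.

Call a $C^\infty$ equivariant form \emph{moderate} if its pointwise norm is at most $Ce^{Ch}$. Since $\Gamma\backslash X$ has finite volume, a moderate form with moderate differential lies in some $\CL_t$. The norms of $F$ at $x$ and $y$ differ by a factor at most $e^{C\operatorname{dist}(x,y)}$, and $V$ is unitary. Hence $\varrho_1^*$ takes every $C^\infty$ equivariant form to a moderate one. For the same reasons, the homotopy operator $\mathcal K$ in the formula $1-\varrho_1^*=d\mathcal K+\mathcal Kd$ preserves moderate forms. A closed $C^\infty$ form $\omega$ is cohomologous to $\varrho_1^*\omega$, which proves surjectivity.

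For injectivity, represent a class in $\oH^i(\CL_t)$ by a form $\omega$ such that $e^{-th}\omega$ is a smooth cochain. The number of $\gamma\in\Gamma$ with $\operatorname{dist}(x,\gamma x)\leq2$ is at most $Ce^{Ch(x)}$, since these elements move the point $\varrho_1(x)$ of $\{h\leq T\}$ by at most $2+2Ch(x)$. So the Sobolev inequality on $B(x,1)$ shows that $\omega$ is moderate. If $\omega=d\eta$ for a $C^\infty$ equivariant form $\eta$, then $\omega=d(\varrho_1^*\eta+\mathcal K\omega)$. This primitive is moderate.
\end{proof}

\section{Low degree cohomologies}

This section relies on the following uniform version of Theorem \ref{local}. It is proved in Section \ref{seclocal}, without reference to $\Gamma$.

\begin{prp}\label{gap}
For every $t_0\geq0$ there is $c>0$ with the following property. Let $P$ be a parabolic subgroup of $G$, let $\nu\in\fa_P$ be dominant with $|\nu|\leq t_0$, and let $\pi$ be a unitary representation of $P$. Then, on the cochains of $\Ind_P^G\pi$, the operator $D_\nu$ has gap $c$ in all degrees $i<\sum_{j:\,G_j\not\subset P}s_j$.
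\end{prp}

\subsection{A gap at infinity}
Assume that $\Gamma$ is not cocompact, and let $h$ be as in Proposition \ref{height}. We work with the cochains of $\Ind_\Gamma^GV$.

\begin{lem}\label{infinity}
For every $t_0\geq0$ there are $c',T>0$ such that $D_{th}$ has gap $c'$ on $\{h\geq T\}$, for all $t\in[0,t_0]$ and in all degrees $i<s_{G,F}$.
\end{lem}
\begin{proof}
Take $c$ from Proposition \ref{gap}, and apply Proposition \ref{height} with $(t_0+1)\delta=c/2$. Let $\omega\in\dom D_{th}$ have degree $i$ and vanish on $\{h<T\}$.

Fix $a$. The open sets $\zeta_a^{-1}(\zeta)$, $\zeta\in\CB$, partition $U_a$ and are permuted by $\Gamma$. For $\zeta=df_\nu$, let $\omega_\zeta$ be the form equal to $\chi_a\omega$ on $\zeta_a^{-1}(\zeta)$ and to zero elsewhere. The stabilizer of $\zeta$ in $\Gamma$ is $\Gamma\cap P_\nu$. So $\omega_\zeta$ is a cochain, with square integrable first derivatives, of
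\[
 \Ind_{\Gamma\cap P_\nu}^GV=\Ind_{P_\nu}^G\bigl(\Ind_{\Gamma\cap P_\nu}^{P_\nu}V\bigr).
\]
The group $P_\nu$ contains no $G_j$. Proposition \ref{gap} for the pair $(P_\nu,t\nu)$, together with \eqref{change}, gives $\|D_{th}\omega_\zeta\|\geq(c-t_0\delta)\|\omega_\zeta\|$. Square this and sum over the $\Gamma$-orbits of $\zeta$ to get the same inequality for $\chi_a\omega$. Then, by Lemma \ref{basic}(c),
\[
 (c-t_0\delta)\|\omega\|\leq\Bigl(\sum_a\|D_{th}(\chi_a\omega)\|^2\Bigr)^{1/2}\leq\|D_{th}\omega\|+\delta\|\omega\| .
\]
Take $c'=c/2$.
\end{proof}

\subsection{Proof of Theorem \ref{shapiro}}
If $\Gamma$ is cocompact, the theorem is Shapiro's lemma. Otherwise it follows from Lemma \ref{moderate} and the next lemma.

\begin{lem}
For every $t_0\geq0$, the map $\oH^i(\CL_0)\to\oH^i(\CL_{t_0})$ is injective if $i\leq s_{G,F}$, and surjective if $i<s_{G,F}$.
\end{lem}
\begin{proof}
Take $c'$ and $T$ from Lemma \ref{infinity}. They serve for all $t\leq t_0$. It therefore suffices to treat the inclusion $\CL_{t-\eps}\subset\CL_t$, where $0<\eps\leq t\leq t_0$ and $\eps\sup|dh|<c'$. Put $f:=th$, and say that a cochain $\omega$ \emph{decays} if $\|e^{\eps h}\omega\|<\infty$. When $\CL_t$ is identified with $\dom d_f$, the subcomplex $\CL_{t-\eps}$ consists of those $\omega$ for which $\omega$ and $d_f\omega$ decay.

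Let $i\leq s_{G,F}$, and let $\omega=d_f\eta$ be a decaying $i$-cochain. We may take $\eta$ orthogonal to $\ker d_f$. Then $d_f^*\eta=0$ and $D_f\eta=\omega$. By Lemma \ref{agmon} in degree $i-1$, the cochain $\eta$ decays. This proves injectivity.

Now let $i<s_{G,F}$. Choose a smooth real function $\varphi$ of $h$ that is $1$ on $\{h\leq T+1\}$ and $0$ on $\{h\geq T+2\}$. Multiply an $i$-cochain $\eta\in\dom D_f$ by a function of $h$ that is $0$ below $T$ and $1$ above $T+1$, and apply Lemma \ref{infinity}. This gives
\[
 \|\eta\|\leq C(\|D_f\eta\|+\|\varphi\eta\|),
\]
with $C$ independent of $\eta$. So the self-adjoint operator $D_f^2+\varphi^2$ is invertible in degree $i$. Given a closed $i$-cochain $\omega$, we may thus write
\[
 \omega=d_fd_f^*\eta+\psi+\varphi^2\eta,\qquad\text{where }\eta\in\dom D_f^2\text{ and }\psi:=d_f^*d_f\eta .
\]
We have $d_f^*\psi=0$, and $d_f\psi=-d_f(\varphi^2\eta)$ has compact support modulo $\Gamma$. By Lemma \ref{agmon}, $\psi$ decays. Hence $\psi+\varphi^2\eta$ is a decaying closed cochain in the class of $\omega$.
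\end{proof}

\subsection{Proof of Theorem \ref{main}}
Write $\Ind_\Gamma^GV=V^\Gamma\oplus\Pi$, where the first summand is the space of constant functions and $\Pi^G=\{0\}$. By Kuga's lemma,
\[
 \Hct^i(G;F\otimes V^\Gamma)=F^G\otimes V^\Gamma\otimes\Hct^i(G;\C).
\]
Every finite-dimensional unitary representation of $G$ is trivial, so $(F\otimes\Pi)^G=\{0\}$. Theorem \ref{shapiro} in degree $0$ now gives $(F\otimes V)^\Gamma=F^G\otimes V^\Gamma$. Thus \eqref{invmap} is the restriction of \eqref{shmap} to a direct summand, and it is injective for $i\leq s_{G,F}$. It remains to show that
\begin{equation}\label{remains}
 \Hct^i(G;F\otimes\Pi)=\{0\}
\end{equation}
in the stated ranges. We have just seen this for $i=0$.

A factor $G_j$ without property (T) is locally isomorphic to $\mathrm{SO}(n,1)$ or $\mathrm{SU}(n,1)$ \cite[\S3.5]{BHV}, and then $r_{G_j}=1$. So if $0<i<r_G$, every factor has (T). Decompose $\Pi=\bigoplus_j\Pi_j$ with $\Pi_j^{G_j}=\{0\}$. Lemma \ref{simple}(b) and \eqref{product}, with $P=G$, give a gap in degree $i$ on each summand. This proves \eqref{remains} for $i<r_G$.

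\begin{lem}\label{factor}
If $\Gamma$ acts trivially on every subrepresentation of $V$ that extends to $G/G_j$, then $\Pi^{G_j}=\{0\}$. The hypothesis holds when $V$ is finite-dimensional.
\end{lem}
\begin{proof}
A smooth vector of $\Pi^{G_j}$ is a continuous $\Gamma$-equivariant map $\phi:G/G_j\to V$. The function $(\phi(x),\phi(y))$ is invariant under the diagonal action of $\Gamma$, and hence, by density, under that of $G/G_j$. So the rule $g\cdot\phi(x):=\phi(gx)$ extends the action of $\Gamma$ on the closed span of the values of $\phi$ to a unitary representation of $G/G_j$. By hypothesis $\phi$ is then $\Gamma$-invariant, so it is constant, and so it is zero. For the last assertion, recall that $G/G_j$ has no nontrivial finite-dimensional unitary representation.
\end{proof}

Let $i<s_{G,F}$. Every multidegree of total degree $i$ has $i_j<r_{G_j,F_j}$ for some $j$. In case (c), Lemmas \ref{factor} and \ref{simple}(b) and formula \eqref{product} give a gap in degree $i$, and \eqref{remains} follows. Case (a) is contained in case (c), unless $F$ is trivial and $G$ does not have (T). In that situation $s_{G,F}=1$.

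In case (b), Lemmas \ref{factor} and \ref{simple}(a) and formula \eqref{product} show that $\Pi$ has no nonzero harmonic $i$-cochain. The space $\oH^i(\Gamma;F\otimes V)$ is finite-dimensional, because $X$ has a cocompact equivariant deformation retract. By Theorem \ref{shapiro}, $\Hct^i(G;F\otimes\Pi)$ is finite-dimensional as well. The image of the closed operator $d$ thus has finite codimension in $\ker d$, and is therefore closed. Now \eqref{hodge} gives \eqref{remains}. This proves Theorem \ref{main}.

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{sharp}]
Theorem \ref{main} gives $(T_n)$ for $n<r_G$. A unitary representation $\pi$ of $G$ is a direct summand of $\Ind_\Gamma^G(\pi|_\Gamma)$, through $v\mapsto(g\mapsto gv)$. So by Theorem \ref{shapiro}, the restriction map $\Hct^i(G;\pi)\to\oH^i(\Gamma;\pi)$ is injective for $i\leq R_G$.

For each $j$, choose an infinite-dimensional irreducible unitary representation $\pi_j$ of $G_j$ with nonzero cohomology in degree $r_{G_j}$. The center of $G_j$ acts trivially on it. Viewed as a representation of $G$, it satisfies $\oH^{r_{G_j}}(\Gamma;\pi_j)\neq\{0\}$, and $\pi_j^\Gamma=\{0\}$ by the Howe--Moore theorem \cite{HM}. Hence $(T_{r_G})$ fails.

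For $V=\pi_1\otimes\dots\otimes\pi_l$, a tensor product of nonzero harmonic cochains gives $\oH^{R_G}(\Gamma;V)\neq\{0\}$. The matrix coefficients of $V$ vanish at infinity \cite{HM}, while $\Gamma$ contains a sequence of distinct elements tending to $1$ in $G/G_j$. So no nonzero subrepresentation of $V|_\Gamma$ extends to $G/G_j$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{arith}]
The assertion for a finite index subgroup $\Gamma'$ implies the assertion for $\Gamma$. Injectivity follows by restriction. Surjectivity follows because the transfer is onto, and sends $v\cup z$ to $(\sum_{\gamma\in\Gamma/\Gamma'}\gamma v)\cup z$ for $v\in F^{\Gamma'}$ and $z\in\Hct^i(G^+;\C)$.

After passing to a finite cover and a finite index subgroup, we may thus assume that $\Gamma$ is torsion free and that $(G^+,\Gamma,F)$ is a product of triples of three kinds. In the first, the group is abelian, the lattice is cocompact, and the representation is a character. In the second, the group is compact and the lattice is trivial. For these two kinds the map is bijective in every degree. In the third, the group is $H\times H_c$, where $H_c$ is compact and $H$ is semisimple without compact factors, and the lattice projects isomorphically onto an irreducible lattice of $H$. The representation is $F'\otimes V$, with $F'$ a representation of $H$ and $V$ a finite-dimensional unitary representation of $H_c$. Theorem \ref{main}(b) applies to this triple, and $R_H\geq R(\mathsf G)$. The K\"unneth formula completes the proof.
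\end{proof}

\section{A result on covariants}

This section is finite-dimensional. It adapts to real groups the optimal destabilizing directions of Kempf \cite{Ke}, using the description of moment polytopes by highest weights \cite{Br} and Kostant's quadratic equations for highest weight vectors.

\subsection{The result}
Let $\nu\in\fs$ be nonzero. Let $L$ be its centralizer in $G$, and let $L_\C$ be its centralizer in the adjoint group of $\fg_\C$. The group $L_\C$ is connected and reductive, and contains $\Ad L$. Let $\fu\subset\fg$ be an eigenspace of $\ad\nu$ with eigenvalue $\lambda>0$. Let $Z\subset\fu^*$ be an $L$-stable set containing a nonzero point.

A \emph{covariant} is an $L_\C$-equivariant polynomial map $\Phi:\fu^*_\C\to W$, homogeneous of some degree $m\geq1$, into an irreducible algebraic representation $W$. We give $W$ an inner product for which $K\cap L$ is unitary and $\fl\cap\fs$ is self-adjoint.

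\begin{prp}\label{covariant}
There are a covariant $\Phi:\fu^*_\C\to W$, a unit vector $w_0\in W$, and an element $\beta\in\fl\cap\fs$ such that
\begin{enumerate}
\item[(a)] $\Phi$ does not vanish identically on $Z$, and $\Phi(Z)\subset(K\cap L)\cdot\C w_0$;
\item[(b)] the stabilizer of $\C w_0$ in $L$ is $L\cap P_\beta$, and $|qw_0|=e^\beta(q)$ for $q\in L\cap P_\beta$;
\item[(c)] $\la\nu,\beta\ra<0$.
\end{enumerate}
\end{prp}

\subsection{Covariants of least slope}
Fix a maximal abelian subspace $\fa_0$ of $\fl\cap\fs$, a Cartan subalgebra of $\fl$ containing it, and compatible positive systems of roots and of restricted roots. Identify weights with vectors by means of the Killing form of $\fg$. If $W$ has highest weight $\mu$, then all its weights have length at most $|\mu|$, and $\mu$ is its only dominant weight of that length. The \emph{slope} of a covariant of degree $m$ into $W$ is $|\mu|/m$.

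\begin{lem}\label{slope}
Among the covariants that do not vanish identically on $Z$, there is one of least slope.
\end{lem}
\begin{proof}
The group $\exp(\R\nu)$ acts on $\fu^*$ by all positive scalars, and $L_\C$ is connected. So each irreducible component $Z'$ of the Zariski closure of $Z$ in $\fu_\C^*$ is an $L_\C$-stable cone, different from $\{0\}$. It suffices to prove the lemma for $Z'$.

By complete reducibility, and because dual representations have highest weights of the same length, the slopes in question are the numbers $|\mu|/m$ such that $\C[Z']$ has a highest weight vector of weight $\mu$ and degree $m\geq1$. The highest weight vectors span a finitely generated domain \cite[Theorem 9.4]{Gs}. Take nonconstant generators of weights $\mu_a$ and degrees $m_a$. The points $\mu/m$ are then exactly the rational convex combinations of the points $\mu_a/m_a$. The Killing form is rational and positive definite on the root lattice. Hence the point of their convex hull nearest to the origin is such a combination.
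\end{proof}

\subsection{A proof of Proposition \ref{covariant}}
Let $\Phi:\fu^*_\C\to W$ be given by Lemma \ref{slope}, with degree $m$ and highest weight $\mu$. The element $\nu$ acts on $W$ by $-m\lambda$, so $\mu\neq0$. For a unit vector $w\in W$, define $\beta(w)\in\fl\cap\fs$ by
\begin{equation}\label{moment}
 \la\beta(w),Y\ra=\operatorname{Re}\,(Yw,w)\qquad(Y\in\fl).
\end{equation}
This map is $(K\cap L)$-equivariant, and $\la\beta(w),\nu\ra=-m\lambda<0$.

The complex conjugate representation $\overline W$ of $L$ extends to an irreducible algebraic representation of $L_\C$, whose highest weight also has length $|\mu|$. The map $\xi\mapsto\Phi(\xi)\otimes\overline{\Phi(\xi)}$ on $\fu^*$ extends to an equivariant polynomial map of degree $2m$. Its components in the irreducible constituents of $W\otimes\overline W$ are covariants. The highest weight of such a constituent is the sum of a weight of $W$ and a weight of $\overline W$, so it has length at most $2|\mu|$. Equality forces $\overline W$ to have highest weight $\mu$, and the constituent to be generated by the tensor product of the two highest weight vectors. The components in all other constituents have smaller slope than $\Phi$, so they vanish on $Z$.

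Let $\xi\in Z$ with $\Phi(\xi)\neq0$, and put $w:=\Phi(\xi)/|\Phi(\xi)|$. By the above, the constituent of highest weight $2\mu$ exists and contains $w\otimes\overline w$. Let $(S_a)$ be an orthonormal basis of $\fl\cap\fs$, and let $(T_b)$ be an orthonormal basis of $\fl\cap\fk$ for $-\la\,,\ra$. The operator $\sum S_a\otimes S_a-\sum T_b\otimes T_b$ commutes with $\fl$. Evaluating it on the tensor product of the highest weight vectors, we see that it acts on this constituent by $|\mu|^2$. Hence
\[
 |\mu|^2=\sum_a|(S_aw,w)|^2-\sum_b|(T_bw,w)|^2\leq|\beta(w)|^2 .
\]

Choose $k\in K\cap L$ such that $\beta:=\beta(kw)$ is a dominant element of $\fa_0$. Then
\[
 (\beta\cdot kw,kw)=|\beta|^2\geq|\beta|\,|\mu|,
\]
whereas $\la\mu',\beta\ra\leq|\mu|\,|\beta|$ for every weight $\mu'$ of $W$. It follows that $|\beta|=|\mu|$, and that every weight occurring in $kw$ equals $\beta$. As $\beta$ is dominant, $\beta=\mu$. So $\beta$ does not depend on $\xi$, and $kw$ is a multiple of a fixed unit highest weight vector $w_0$. This proves (a) and (c).

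The same inequalities show that $\C w_0$ is the eigenspace of $\beta$ with the largest eigenvalue. It is therefore stable under $L\cap P_\beta$. An element of $K\cap L$ that stabilizes $\C w_0$ fixes $\beta(w_0)=\beta$, and so lies in $P_\beta$. Since $L=(K\cap L)(L\cap P_\beta)$, the stabilizer is exactly $L\cap P_\beta$. By \eqref{moment}, the positive character $q\mapsto|qw_0|$ has differential $\la\beta,\cdot\,\ra$. This proves (b).

\section{A proof of Theorem \ref{local}}\label{seclocal}

Assume for now that $\fg$ is simple, and fix $i<\min\{r_{G,F},q_{G,F}\}$. Consider pairs $(P,\nu)$ in which $P$ is a proper parabolic subgroup and $\nu\in\fa_P$ is dominant. A \emph{witness} for $(P,\nu)$ is a unitary representation $\pi$ of $P$ such that $\Ind_P^G\pi$ has a nonzero $D_\nu$-harmonic $i$-cochain. We will show that there is none.

\begin{lem}\label{ends}
If $\pi$ is a witness for $(P,\nu)$, then $\nu\neq0$, and $N$ acts nontrivially in $\pi$.
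\end{lem}
\begin{proof}
Since $P$ is not unimodular, $\Ind_P^G\pi$ has no nonzero invariant vector. So $\nu\neq0$, by Lemma \ref{simple}(a). If $N$ acts trivially, write $\pi$ as a direct integral of irreducible unitary representations of $L$. One of the fibers, say $\sigma$, is again a witness. By \eqref{hodge}, $\Hct^i(G;F\otimes\Ind_P^G(e^\nu\otimes\sigma))\neq\{0\}$. This contradicts $i<q_{G,F}$.
\end{proof}

\begin{lem}\label{descent}
If $(P,\nu)$ has a witness, then so does some pair $(Q,\nu')$ with $|\nu'|<|\nu|$.
\end{lem}
\begin{proof}
\emph{Step 1: the choice of a witness.} We have $\nu\neq0$, so $P_\nu$ is proper. Inducing in stages, we may assume that $P=P_\nu$. The ring $\oU(\fn_\C)$ is Noetherian. So we can choose a witness $\pi$ whose annihilator $I\subset\oU(\fn_\C)$ is maximal among the annihilators of witnesses for $(P,\nu)$. The ideal $I$ is two-sided and $\Ad(P)$-stable.

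By Lemma \ref{ends}, there is a largest eigenvalue $\lambda>0$ of $\ad\nu$ whose eigenspace $\fu$ acts nontrivially in $\pi$. Modulo the higher eigenspaces, which act trivially, $\fu$ is an abelian ideal of $\fp$ that is centralized by $N$. It therefore has a spectral measure on $\fu^*$. This measure is equivariant for $P$, which acts on $\fu^*$ through $L$. Its support $Z$ is $L$-stable and contains a nonzero point. Take $\Phi$, $w_0$ and $\beta$ from Proposition \ref{covariant}, and let $m$ be the degree of $\Phi$.

The coordinates of $\Phi$ are elements of the symmetric power $S^m(\fu_\C)$. Let $J\subset\oU(\fn_\C)$ be the sum of $I$ and the span of their symmetrizations. This space is $\Ad(P)$-stable. Up to the factor $(\sqrt{-1})^m$, each symmetrized coordinate acts in $\pi$ by the spectral integral of that coordinate. Since $\Phi$ does not vanish identically on $Z$, we have $J\supsetneq I$. By the maximality of $I$,
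\begin{equation}\label{nowitness}
 \text{no witness for $(P,\nu)$ is annihilated by $J$.}
\end{equation}
In particular, the spectral subspace of $\{\Phi=0\}$, which is a subrepresentation, is not a witness. Replace $\pi$ by its orthogonal complement. This is a witness annihilated by $I$, and its spectral measure is concentrated on $Z\cap\{\Phi\neq0\}$.

\emph{Step 2: imprimitivity.} Put $Q:=(L\cap P_\beta)N$. For all small $\eps>0$ we have $Q=P_{\nu+\eps\beta}$, and both $\nu$ and $\beta$ lie in $\fa_Q$. Let $H$ be the kernel of the character $e^\beta$ of $Q$. Let $P$ act on $W$ through $L$, and consider vectors of $W$ up to scalars of absolute value $1$. By Proposition \ref{covariant}, $\Phi$ maps $Z\cap\{\Phi\neq0\}$ to the $P$-orbit of $w_0$, and the stabilizer of $w_0$ is $H$. The image of the spectral measure is thus a system of imprimitivity on $P/H$. By Mackey's theorem \cite{Mac},
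\[
 \pi=\Ind_H^P\pi_1
\]
for a unitary representation $\pi_1$ of $H$. In this realization, a function $\varphi$ on $P/H$ acts as multiplication by $x\mapsto\varphi(x^{-1}H)$.

Put $h:=f_{Q,\beta}$, which is an $H$-invariant potential. For $x=qk$ with $q\in Q$ and $k\in K\cap L$, we have $|x^{-1}w_0|=e^{-h(xK)}$. Hence, on the cochains of
\begin{equation}\label{stages}
 \Ind_P^G\pi=\Ind_H^G\pi_1=\Ind_Q^G(\Ind_H^Q\pi_1),
\end{equation}
the spectral integral of $|\Phi|$ acts as multiplication by $e^{-h}$.

\emph{Step 3: decay in both directions.} Let $\omega\neq0$ be a $D_\nu$-harmonic $i$-cochain of \eqref{stages}. It is smooth, so it lies in the domain of every coordinate of $\Phi$. Hence $\|e^{-h}\omega\|<\infty$, and
\begin{equation}\label{decay1}
 \|e^{-\eps h}\omega\|<\infty\qquad\text{for }0<\eps\leq1 .
\end{equation}

We claim that $D_\nu$ has a gap in degree $i$ on $\{h\geq T\}$ for some $T$. Otherwise there are unit $i$-cochains $\omega_n\in\dom D_\nu$ that vanish on $\{h<n\}$ and satisfy $\|D_\nu\omega_n\|\to0$. The coefficients of $\omega_n$ lie in the spectral subspace of $\{|\Phi|\leq e^{-n}\}$. So \eqref{weak} holds for every $u\in J$, and Lemma \ref{limit} contradicts \eqref{nowitness}. This proves the claim. Lemma \ref{agmon} now gives
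\begin{equation}\label{decay2}
 \|e^{\eps h}\omega\|<\infty\qquad\text{for all small }\eps>0 .
\end{equation}

\emph{Step 4: the new pair.} Take $\eps>0$ small and put $\nu':=\nu+\eps\beta$. It is dominant for $Q$, and $|\nu'|<|\nu|$ because $\la\nu,\beta\ra<0$. Since $f_{\nu'}=f_\nu+\eps h$, we have
\[
 d_{\nu'}(e^{-\eps h}\omega)=e^{-\eps h}d_\nu\omega=0,\qquad d_{\nu'}^*(e^{\eps h}\omega)=e^{\eps h}d_\nu^*\omega=0 .
\]
By \eqref{decay1}, \eqref{decay2} and Lemma \ref{basic}(b), these equations hold for the closed operators. Thus $e^{\eps h}\omega$ is orthogonal to the image of $d_{\nu'}$, while
\[
 (e^{-\eps h}\omega,e^{\eps h}\omega)=\|\omega\|^2\neq0 .
\]
So the closed cochain $e^{-\eps h}\omega$ does not lie in the closure of that image. By \eqref{hodge} it has a nonzero harmonic component. Therefore $\Ind_H^Q\pi_1$ is a witness for $(Q,\nu')$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{gap} and Theorem \ref{local}]
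We keep $\fg$ simple and $i$ fixed. Suppose that we are given pairs $(P_n,\nu_n)$ with $|\nu_n|$ bounded, unitary representations $\pi_n$ of $P_n$, and unit $i$-cochains $\omega_n$ of $\Ind_{P_n}^G\pi_n$ with $\|D_{\nu_n}\omega_n\|\to0$. There are finitely many parabolic subgroups up to conjugation by $K$. So, after conjugating and passing to a subsequence, $P_n=P$ and $\nu_n\to\nu$. By \eqref{change}, $\|D_\nu\omega_n\|\to0$. Lemma \ref{limit}, applied to $\bigoplus\pi_n$, shows that $(P,\nu)$ has a witness.

In particular, if some pair has a witness, then among such pairs there is one with $|\nu|$ minimal. This contradicts Lemma \ref{descent}. Hence no pair has a witness, and no sequence as above exists. This proves Proposition \ref{gap} for simple $\fg$.

For general $G$, let $i<\sum_{j:\,G_j\not\subset P}s_j$. Every multidegree of total degree $i$ has $i_j<s_j$ for some $j$ with $P_j\neq G_j$. So \eqref{product} reduces Proposition \ref{gap} to the simple case. A gap in degree $i$ forces the $i$-th cohomology of $d_\nu$ to vanish, and by Section \ref{secpar} this is Theorem \ref{local}.
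\end{proof}

\begin{thebibliography}{BHKM}

\bibitem[Ag]{Ag} S. Agmon, \emph{Lectures on exponential decay of solutions of second-order elliptic equations}, Mathematical Notes 29, Princeton University Press, 1982.

\bibitem[BBBS]{BBBS} S. Bader, S. Bader, U. Bader and R. Sauer, \emph{Fixed point properties and cohomology of Banach representations of arithmetic groups}, arXiv:2609.24951.

\bibitem[BGGS]{BGGS} U. Bader, M. Glasner, Y. Gorfine and R. Sauer, \emph{On the unitary cohomology of semisimple groups}, arXiv:2609.08652.

\bibitem[BS]{BS} U. Bader and R. Sauer, \emph{Higher Kazhdan property and unitary cohomology of arithmetic groups}, arXiv:2308.06517.

\bibitem[BHV]{BHV} B. Bekka, P. de la Harpe and A. Valette, \emph{Kazhdan's property (T)}, Cambridge University Press, 2008.

\bibitem[Bo1]{Bo1} A. Borel, \emph{Introduction aux groupes arithm\'etiques}, Hermann, 1969.

\bibitem[Bo2]{Bo2} A. Borel, \emph{Stable real cohomology of arithmetic groups}, Ann. Sci. \'Ecole Norm. Sup. (4) 7 (1974), 235--272.

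\bibitem[BW]{BW} A. Borel and N. Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, second edition, American Mathematical Society, 2000.

\bibitem[Br]{Br} M. Brion, \emph{Sur l'image de l'application moment}, Lecture Notes in Math. 1296, Springer, 1987, 177--192.

\bibitem[BHKM]{BHKM} B. Br\"uck, S. Hughes, D. Kielak and P. Mizerka, \emph{Non-vanishing unitary cohomology of low-rank integral special linear groups}, arXiv:2410.22310.

\bibitem[BL]{BL} J. Br\"uning and M. Lesch, \emph{Hilbert complexes}, J. Funct. Anal. 108 (1992), 88--132.

\bibitem[Fr]{Fr} J. Franke, \emph{Harmonic analysis in weighted $L_2$-spaces}, Ann. Sci. \'Ecole Norm. Sup. (4) 31 (1998), 181--279.

\bibitem[GR]{GR} H. Garland and M. S. Raghunathan, \emph{Fundamental domains for lattices in ($\R$-)rank 1 semisimple Lie groups}, Ann. of Math. 92 (1970), 279--326.

\bibitem[Gr]{Gr} H. Grobner, \emph{Residues of Eisenstein series and the automorphic cohomology of reductive groups}, Compos. Math. 149 (2013), 1061--1090.

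\bibitem[Gs]{Gs} F. Grosshans, \emph{Algebraic homogeneous spaces and invariant theory}, Lecture Notes in Math. 1673, Springer, 1997.

\bibitem[HM]{HM} R. Howe and C. Moore, \emph{Asymptotic properties of unitary representations}, J. Funct. Anal. 32 (1979), 72--96.

\bibitem[Ke]{Ke} G. Kempf, \emph{Instability in invariant theory}, Ann. of Math. 108 (1978), 299--316.

\bibitem[LY]{LY} E. Leuzinger and R. Young, \emph{Filling functions of arithmetic groups}, Ann. of Math. 193 (2021), 733--792.

\bibitem[LS]{LS} J.-S. Li and B. Sun, \emph{Low degree cohomologies of congruence groups}, Sci. China Math. 62 (2019), 2287--2308; arXiv:1901.00719.

\bibitem[LP]{LP} A. L\'opez Neumann and J. Paucar, \emph{Quantitative polynomial cohomology and applications to $L^p$-measure equivalence}, arXiv:2512.18463.

\bibitem[Mac]{Mac} G. W. Mackey, \emph{Unitary representations of group extensions I}, Acta Math. 99 (1958), 265--311.

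\bibitem[Mar]{Mar} G. A. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem[Ne]{Ne} E. Nelson, \emph{Analytic vectors}, Ann. of Math. 70 (1959), 572--615.

\bibitem[Po]{Po} N. S. Poulsen, \emph{On $C^\infty$-vectors and intertwining bilinear forms for representations of Lie groups}, J. Funct. Anal. 9 (1972), 87--120.

\bibitem[Ra]{Ra} M. S. Raghunathan, \emph{A note on quotients of real algebraic groups by arithmetic subgroups}, Invent. Math. 4 (1968), 318--335.

\bibitem[VZ]{VZ} D. Vogan and G. Zuckerman, \emph{Unitary representations with non-zero cohomology}, Compositio Math. 53 (1984), 51--90.

\bibitem[Wi]{Wi} E. Witten, \emph{Supersymmetry and Morse theory}, J. Differential Geom. 17 (1982), 661--692.

\end{thebibliography}

\end{document}
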